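# On Spectral Gaps for Disordered Systems: Glauber Dynamics for the Antiferromagnetic Ising Model up to Kesten–Stigum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large fixed $d$, we prove that Glauber dynamics for the antiferromagnetic Ising model on the random $d$-regular graph has relaxation time $O(n)$ exactly when the inverse temperature is below the Kesten–Stigum threshold. Throughout this range, the chain therefore mixes in $O(n^2)$ steps from every initial state. The proof reduces the spectral gap, for every $d\ge3$, to the absence of nontrivial approximate fixed points of belief propagation. We exclude these fixed points for large $d$ using a quantitative Gaussianity theorem for vectors near the spectral edge.

## 1 Introduction

The antiferromagnetic Ising model on an $n$-vertex graph $G=(V,E)$ at inverse temperature $\beta\ge0$ weights each cut by $e^{\beta\cdot\text{size}}$. Equivalently,
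$$\mu(\sigma)\propto\prod_{uv\in E}(1-\theta\sigma_u\sigma_v),\qquad \sigma\in\{\pm1\}^V,\quad \theta=\tanh(\beta/2).$$
A step of *Glauber dynamics* resamples a uniformly random spin given the others. The *relaxation time* is the inverse spectral gap of this chain.

On the random $d$-regular graph, the relevant parameter is $\rho=\theta\sqrt{d-1}$. The *Kesten–Stigum threshold* $\beta_{\mathsf{KS}}(d)$ is defined by $\rho=1$. Bencs, Huang, Lee, Liu and Regts [BHLLR26] describe the longstanding conjecture that four transitions occur there: static, analytic, computational and dynamical. Below the threshold, replica symmetry [CLMS22], zero-freeness and efficient counting [BHLLR26, CWZ26], and sampling by annealing [GŠZ26] are known. These results leave open whether Glauber dynamics mixes rapidly, since none of them excludes a trap of exponentially small Gibbs mass.

### 1.1 Main Results

We prove the dynamical prediction, at the exact threshold, for all large degrees.

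**Theorem 1.1 (Mixing).** There is an absolute constant $d_0$ such that the following hold for every $d\ge d_0$ and a uniformly random $d$-regular graph.

1. For $\beta<\beta_{\mathsf{KS}}(d)$ and $\eta>0$ there is $C=C(d,\beta,\eta)$ such that, for large $n$, the relaxation time is at most $Cn$ with probability at least $1-\eta$. On this event, the chain reaches total variation distance $\varepsilon$ from every initial state in $O(n^2+n\log(1/\varepsilon))$ steps.
2. For $\beta\ge\beta_{\mathsf{KS}}(d)$, the relaxation time divided by $n$ tends to infinity in probability.

The second part follows from standard arguments. The first combines two results about *belief propagation*, the map on real messages given by
$$\mathsf{BP}(x)_{u\to v}=\sum_{w\sim u,\ w\ne v}\psi(x_{w\to u}),\qquad \psi(x)=-\operatorname{artanh}(\theta\tanh x).$$
Call a graph sequence *rigid* if $|\mathsf{BP}(x)-x|^2=o(n)$ implies $|x|^2=o(n)$. *Typical* sequences are defined in Section 2.2 by four standard properties of random regular graphs.

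**Theorem 1.2 (Reduction).** Let $d\ge3$ and $\rho<1$. Along every rigid typical sequence, the relaxation time is $O(n)$.

**Theorem 1.3 (Fixed Points).** Let $d\ge d_0$ and $\rho<1$. Every typical sequence is rigid.

**Remark (Limitations).** We do not compute $d_0$. For $3\le d<d_0$, Theorem 1.2 reduces the problem to rigidity, which we leave open. We also do not prove $O(n\log n)$ mixing. The dependence of $C$ on $\eta$ comes from short cycles.

### 1.2 Prior Work

**Markov Chains.** Glauber dynamics mixes optimally for $\beta<1/(4\sqrt{d-1})$ [AKV24], and a hybrid sampler covers twice this range [KLR22]. For comparison, $\beta_{\mathsf{KS}}\sim2/\sqrt d$. Recent Bochner-type arguments [GJMPPS26, CL26, Sch26] expand the squared generator into local terms. We start from the same expansion and retain pairs at all bounded distances.

**Simulated Annealing.** The closest result for this model is due to Galanis, Štefankovič and Zhang [GŠZ26]. They sample for all $d\ge3$ and $\beta<\beta_{\mathsf{KS}}$ by annealing with block updates. Their analysis also uses an expansion indexed by trees, and it does not require rapid mixing.

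**Mean-Field Models.** A spectral gap for the Sherrington–Kirkpatrick model at all $\beta<1$ was obtained in [Ope26]; see the account in [DHMR26]. That proof also controls all approximate fixed points, there of the TAP equations, but proceeds by stochastic localization. Our Section 6.2 is a version of the Bray–Moore count of TAP solutions [BM80].

**Almost Eigenvectors.** Backhausz and Szegedy [BS19] proved that almost eigenvectors of random regular graphs are locally Gaussian, using a star–edge entropy inequality (see also [Bow10]) and heat flow. Section 5 builds on their method. A different quantitative development appears in [HHW26]. Our martingale Gaussian approximation is in the spirit of [EMZ20].

## 2 Technical Overview

### 2.1 From Slow Modes to Fixed Points

For $r\in(-1,1)^E$, the *Bethe Hessian* (see [WF09]) is the symmetric matrix with
$$y^\top\Delta(r)y=\sum_vy_v^2+\sum_{uv\in E}\frac{r_{uv}^2(y_u^2+y_v^2)-2r_{uv}y_uy_v}{1-r_{uv}^2}.$$

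**The Reduction.** Inside a large ball, a function splits orthogonally into an affine part and parts indexed by subtrees. In the squared generator, the subtree parts form a sum of squares, and the affine parts produce $\Delta(r)$. Rigidity makes this matrix positive on the configurations that a slow eigenfunction can see.

**Excluding Fixed Points.** Let $q$ be the mean squared magnetization of a fixed point. A first moment computation excludes $q\ge d^{-c_0}$. Reaching the exact threshold also requires excluding arbitrarily small $q$ at fixed $d$. In that range, the fixed point equation gives, roughly,
$$0\ge L+q\Phi+3q^2,$$
where $L$ is the distance of a Rayleigh quotient from the spectral edge and $\Phi$ is a fourth cumulant. We prove $\Phi\ge-(\sqrt{32/3}+o_d(1))\sqrt L$. The right side is then at least $(1/3-o_d(1))q^2$, a contradiction.

### 2.2 Preliminaries

**Typical Sequences.** Let $A$ be the adjacency matrix. The *star law* $P_a$ of a labelling $a$ is the law of the labels at a uniform vertex and its $d$ neighbors in random order. Write $P_a^e$ for its edge marginal and $H$ for entropy. A sequence of $d$-regular graphs is *typical* if:

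* **(G1)** All nontrivial eigenvalues of $A$ have modulus at most $2\sqrt{d-1}+o(1)$.
* **(G2)** For each $\varepsilon>0$ there is $\delta>0$ such that, eventually, every set of $s\le\delta n$ vertices spans at most $(1+\varepsilon)s$ edges.
* **(G3)** For each $k$, the number of $k$-cycles is bounded.
* **(G4)** For each $k$, eventually $\sum_{a\in[k]^V}\exp\big(-n[H(P_a)-\frac d2H(P_a^e)]\big)\le e^{\sqrt n}$.

For every $\eta>0$ there are events of probability at least $1-\eta$, for large $n$, such that every sequence drawn from them is typical. Indeed, (G1) is Friedman's theorem [Fri08], and (G2) and (G3) are standard first moment bounds. For (G4), there are polynomially many star laws. The expected number of labellings with law $P$ is at most $n^{O(1)}e^{n[H(P)-\frac d2H(P^e)]}$ [Bow10, BS19], so Markov's inequality applies.

**Operators.** Let $\mathbb E_\Lambda$ be conditional expectation under $\mu$ given the spins outside $\Lambda$. Put
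$$Q_\Lambda=I-\mathbb E_\Lambda,\qquad \mathcal L=\sum_vQ_v.$$
The Glauber transition operator is $I-\mathcal L/n$. The projections $Q_\Lambda$ and $Q_{\Lambda'}$ commute if the sets are nested, or are disjoint and nonadjacent. Balls are denoted $B(v,R)$.

### 2.3 Proof of Theorem 1.1

If the bound in part 1 failed on the events above, we could select a typical sequence contradicting Theorems 1.2 and 1.3. The mixing bound follows from $\min\mu\ge e^{-O(n)}$.

For part 2, suppose the relaxation time is $O(n)$ along a typical sequence. The disagreement percolation argument of [BKMP05] then gives $\|\mathbb E_{B(v,R)}\sigma_v\|_{L^2(\mu)}\le Ce^{-cR}$. The fields induced on any fixed ball by distant spins therefore vanish, so $\mu$ converges locally to the free Ising measure on the tree. That measure inherits the exponential bound. For $\rho\ge1$, however, testing against the sum of the boundary spins gives a lower bound $c/\sqrt R$. ∎

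## 3 Reduction from the Spectral Gap to Rigidity

We prove Theorem 1.2. Constants in this section depend on $d$ and $\rho<1$, and $\|\cdot\|$ is the $L^2(\mu)$ norm.

Suppose the gap $\lambda$ of $\mathcal L$ tends to zero along a subsequence. Deleting one edge changes the gap by a bounded factor. By (G3), we can delete a slowly growing number of edges so that the girth tends to infinity and still $\lambda\to0$. Rigidity is preserved. We work with these pruned graphs.

### 3.1 Trees and the Bethe Hessian

**Lemma 3.1.** Let $\Lambda$ induce a forest, and condition on the spins outside it.

(a) The edge correlation coefficients satisfy $|r_e|\le\theta$, and the correlation matrix is $\Delta(r)^{-1}$. For any $|r_e|\le\theta$ on a forest of maximum degree $d$, we have $\Delta(r)\succeq(1-\rho)^2$.

(b) $\|Q_\Lambda h\|^2\le C\sum_{v\in\Lambda}\|Q_vh\|^2$.

(c) Suppose $B(o,j)\cap\Lambda\subseteq\Lambda'\subseteq\Lambda$, and $h$ depends within $\Lambda$ only on $B(o,k)$. Then
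$$\mathbb E_\Lambda(\mathbb E_{\Lambda'}h-\mathbb E_\Lambda h)^2\le C_k\rho^{2j}\,\mathbb E_\Lambda h^2.$$

*Proof.* If $a,b$ are the magnetizations at the ends of $e$ after its removal, then
$$r_e=-\theta\sqrt{\frac{(1-a^2)(1-b^2)}{(1-\theta^2a^2)(1-\theta^2b^2)}}.\tag{1}$$
Root each component at a leaf, with parent map $p$. For standardized spins $s_v$, the variables $(s_v-rs_{p(v)})/\sqrt{1-r^2}$ are orthonormal, where $r=r_{vp(v)}$ and $r=0$ at roots. The inverse correlation matrix thus has quadratic form $\sum_v(y_v-ry_{p(v)})^2/(1-r^2)$, which equals $y^\top\Delta(r)y$. Each vertex has at most $d-1$ children, so this is at least $(1-\rho)^2|y|^2$.

Part (a) gives spectral independence under every pinning. On bounded-degree graphs with marginals bounded below, spectral independence implies a Glauber gap $\Omega(1/|\Lambda|)$ [CLV21]. This is (b).

Since $|\psi'|\le\theta$, flipping one of the $O((d-1)^j)$ spins at distance $j+1$ changes $\mathbb E_{B(o,j)\cap\Lambda}h$ by at most $C_k\theta^j(\mathbb E_\Lambda h^2)^{1/2}$. Now (b) and Jensen's inequality give (c). ∎

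**Lemma 3.2.** There are $c,\delta>0$ such that, for large $n$, $\Delta(r)\succeq c$ whenever $|r_e|\le\theta$ and $\sum_e|r_e+\theta|\le\delta n$.

*Proof.* Let $|y|=1$ and let $K$ be large. Choose cutoffs $\chi_1^2+\chi_2^2=1$ that are $O(1/\log K)$-Lipschitz in $\log|y_v|$, with $\chi_1=0$ for $|y_v|\le K/\sqrt n$ and $\chi_2=0$ for $|y_v|\ge K^2/\sqrt n$. Put $y^i=\chi_iy$. Since $|st|\log^2|s/t|\le C(s^2+t^2)$,
$$y^\top\Delta y=\sum_{i=1,2}(y^i)^\top\Delta y^i+O(\log^{-2}K).$$
For $y^2$, replacing $\Delta(r)$ by $(1+\rho^2+\theta A)/(1-\theta^2)$ on the unpruned graph costs $O(K^4\delta)+o(1)$. By (G1), this matrix is at least $(1-\rho)^2-o(1)$.

The vector $y^1$ has support of size at most $n/K^2$. Insert its vertices in decreasing order of $|y^1_v|$, discarding edges that close cycles. By (G2) and the growing girth, at most $\varepsilon j$ edges are discarded among the first $j$ vertices, where $\varepsilon\to0$ as $n\to\infty$ and then $K\to\infty$. Hence the sum of $\min(|y^1_u|,|y^1_v|)^2$ over discarded edges is at most $\varepsilon$. By Cauchy–Schwarz, these edges contribute at least $-C\sqrt\varepsilon$. Lemma 3.1(a) applies to the remaining forest. Choose $K$ large and then $\delta$ small. ∎

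### 3.2 Decomposition of a Slow Eigenfunction

Let $\mathcal Lf=\lambda f$ and $g_v=Q_vf$, normalized by $\sum_v\|g_v\|^2=1$. Then $\|\sum_vg_v\|^2=\lambda$. For nonadjacent $v,w$, we have $\langle g_v,g_w\rangle=\|Q_wg_v\|^2\ge0$. Consequently, for every $k\ge1$,
$$\sum_{\operatorname{dist}(v,w)\le k}\langle g_v,g_w\rangle\le\lambda,\qquad\sum_{v,w}\|Q_wg_v\|^2\le C.\tag{2}$$
Below, $\lim$ means $n\to\infty$ and then $R\to\infty$, along subsequences on which the countably many bounded quantities involved converge.

**Orthogonal Components.** Fix a ball $\Lambda=B(o,R)$ and condition on its exterior. Let $P_0$ project onto affine functions of its spins. For a subtree $T\subseteq\Lambda$, the projection $\mathbb E_{\Lambda\setminus T}$ preserves affine functions, and so commutes with $P_0$. On $\ker P_0$ it vanishes when $|T|\le1$. The Markov property then gives, on $\ker P_0$,
$$\mathbb E_{\Lambda\setminus T}\mathbb E_{\Lambda\setminus T'}=\mathbb E_{\Lambda\setminus(T\cap T')}.$$
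Möbius inversion produces mutually orthogonal projections $P_T$, indexed by subtrees with $|T|\ge2$, such that
$$\mathbb E_{\Lambda\setminus T}(I-P_0)=\sum_{T'\subseteq T}P_{T'}.$$

Let $\hat s=\Delta(r)s$ be the basis dual to the standardized spins. The function $g_v$ is orthogonal to all functions not involving $\sigma_v$. Hence $P_Tg_v=0$ unless $v\in T$, and
$$P_0g_v=a_v\hat s_v,\qquad a_v=\mathbb E_\Lambda[g_vs_v].$$
Write $b_v=\mathbb E_\Lambda[f\hat s_v]$. We use $\Lambda=B(v,R)$ for $a_v$ and $b_v$.

For an edge $e$ of $\Lambda$, let $\Lambda_1,\Lambda_2$ be its two sides. A superscript $e$ refers to the model with $e$ deleted, whose norms are comparable to those of $\mu$. Put $\Pi_e=Q^e_{\Lambda_1}Q^e_{\Lambda_2}$. For any $h$, the difference $h-\Pi_eh$ is a sum of two functions, each independent of one side. Thus
$$P_T=P_T\Pi_e\qquad\text{if }e\in T.\tag{3}$$

**Lemma 3.3 (Uniform Bounds).** Assign to each edge a ball of radius $R$ centered within distance $k$ of it. For large $n$, uniformly in large $R$,
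$$\sum_e\|\Pi_ef\|^2+\sum_e\sum_{w\in\Lambda}\|Q_w^e\Pi_ef\|^2\le C_k.$$
Consequently, using balls centered at $v$ and at an endpoint of $e$, respectively,
$$\sum_v\Big(\|b_v\|^2+\sum_{T\ni v}\|P_Tf\|^2\Big)\le C,\qquad\sum_e\sum_{T\ni e}\sum_{v\in T}\|P_Tg_v\|^2\le C.\tag{4}$$

*Proof.* Call the double sum $X^2$. Lemma 3.1(b) gives $\sum_e\|\Pi_ef\|^2\le CX^2$. We have $\mathcal L^ef=\lambda f+h_e$ with $\sum_e\|h_e\|^2\le C$. Pair this equation with $\Pi_ef$ in $L^2(\mu^e)$. Every $w$ outside the outer boundary $\partial\Lambda$ contributes $\|Q_w^e\Pi_ef\|^2$, by commutation.

A boundary vertex $w$ adjacent to $\Lambda_1$ contributes $\langle Q_wQ^e_{\Lambda_1}h,Q_wh\rangle$, where $h=Q^e_{\Lambda_2}f$. Flipping $\sigma_w$ tilts the law on $\Lambda_1$ by a bounded affine function of the spin of its neighbor. The covariance bound in Lemma 3.1(a) therefore gives
$$\sum_w\|Q_wQ^e_{\Lambda_1}h\|^2\le C\Big(\sum_w\|Q_wh\|^2+\|\Pi_ef\|^2\Big),$$
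with sums over these boundary vertices. Also $\|Q_wh\|^2\le C\sum_{v\in\Lambda_2}\|Q_wg_v\|^2$. Each pair $(w,v)$ arises from $O(k+1)$ edges, since $e$ lies on their connecting path at distance $R+O(k+1)$ from $w$. By (2), $\sum_e\sum_w\|Q_wh\|^2\le C_k$. The other side is symmetric. Altogether, $X^2\le C\lambda X^2+C_k(X+1)$, so $X\le C_k$.

The bounds on $P_Tf$ and $P_Tg_v$ follow from (3), since $\Pi_eg_v=Q_v\Pi_ef$ for $v\in\Lambda\setminus e$. Finally, applying $Q_v$ to the decomposition of $f$ gives
$$b_vQ_vs_v=g_v-Q_v\sum_{T\ni v}P_Tf.$$
Since $\mathbb E_\Lambda(Q_vs_v)^2\ge c$, this bounds $b_v$. ∎

**Lemma 3.4 (Changing the Center).** Fix $k$. For $|T|\le k$, moving the center of $\Lambda$ within $T$ changes the families $(P_Tg_v)$ and $(P_Tf)$ by families whose total squared norm has $\lim$ zero. The same holds for $(a_v)$, also when multiplied by a bounded Lipschitz function of nearby edge correlations. Those correlations may be computed in any tree between $B(v,R-k)$ and $B(v,R+k)$.

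*Proof.* Call a family $(F_o)$ of bounded total squared norm *quasi-local* if
$$\sup_R\limsup_n\sum_o\|Q_{B(o,R)\setminus B(o,j)}F_o\|^2\to0\qquad(j\to\infty).$$
By (2), the limits of $\sum_{\operatorname{dist}(v,w)=i}\|Q_wg_v\|^2$ are summable in $i$. Lemma 3.1(b) shows that $(g_v)$ is quasi-local. So is $(\Pi_e^{(j)}f)$ for fixed $j$, where $\Pi_e^{(j)}$ uses the two sides truncated to depth $j$.

A quasi-local $F_o$ can be approximated by a function of the spins in $B(o,j)$ and those outside $B(o,R+k)$. On such a function, each operation in the statement acts by a matrix of bounded size. Its entries are Lipschitz functions of conditional laws of the spins in $B(o,j)$. By Lemma 3.1(c), these laws change by $O_j(\rho^R)$ in $L^2$, conditionally on the exterior of $B(o,R+k)$. This proves the claim for quasi-local families.

For $f$, fix $e\in T$. We have $\Pi_e-\Pi_e^{(j)}=(I-\Pi_e^{(j)})\Pi_e$. Pair this expression with a function of $\sigma_T$ and the exterior, and apply Lemma 3.1(c) on each side. This gives
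$$\|P_Tf-P_T\Pi_e^{(j)}f\|\le C_k\rho^j\|\Pi_ef\|.$$
Use Lemma 3.3 and let $j\to\infty$. ∎

### 3.3 Proof of Theorem 1.2

Let $x^R(\sigma)$ be the $R$th iterate of $\mathsf{BP}$ from $x^0_{u\to v}=\sigma_u\cdot\infty$. Let $r^R(\sigma)$ be the corresponding correlations (1), and set
$$\mathcal B=\lim\mathbb E\big[a^\top\Delta(r^R)a\big].$$

**The Affine Part.** Lemma 3.1(b,c), applied in a ball around each edge, gives for every $h$
$$\mathbb E\big[h^2|x^{R+1}-x^R|^2\big]\le C\rho^{2R}n\|h\|^2+C_R\sum_w\|Q_wh\|^2.$$
Sum this over $h=g_v$ and use (2). Under the probability measure $\nu=\sum_vg_v^2\,\mu$, the mean of $|\mathsf{BP}(x^R)-x^R|^2/n$ has $\lim$ zero. Rigidity gives
$$\lim\nu(|x^R|^2>\delta n)=0\qquad\text{for every }\delta>0.$$
The same holds for $|a|^2\mu$, because $a_v^2\le\mathbb E_{B(v,R)}g_v^2$ and resampling one ball changes $|x^R|^2$ by $O_R(1)$. By (1) and Lemma 3.2,
$$\mathcal B\ge c\lim\mathbb E|a|^2.\tag{5}$$

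**The Sum of Squares.** Expand each inner product in (2) in $B(v,R)$. By Lemma 3.4 and $\mathbb E_\Lambda[\hat s_v\hat s_w]=\Delta_{vw}$, the affine parts sum to $\mathcal B$. For fixed $k$, quasi-locality of $(g_v)$ shows that subtrees of size greater than $j$ contribute an amount tending to zero with $j\to\infty$. Moreover, (4) and Lemma 3.4 give
$$\sum_j(j-1)\lim\sum_{|T|=j}\sum_{v\in T}\|P_Tg_v\|^2\le C.$$
The expansion is therefore absolutely summable over sizes and distances. Letting $k\to\infty$ in (2),
$$0\ge\mathcal B+\sum_j\lim\sum_{|T|=j}\Big\|\sum_{v\in T}P_Tg_v\Big\|^2.$$
By (5), every term vanishes and $\lim\mathbb E|a|^2=0$.

On the other hand, (4), quasi-locality and Lemma 3.4 give
$$1=\sum_v\langle f,g_v\rangle=\lim\Big[\sum_v\langle b_v,a_v\rangle+\sum_{|T|\le j}\Big\langle P_Tf,\sum_{v\in T}P_Tg_v\Big\rangle\Big]+o_{j\to\infty}(1).$$
The limit is zero by Cauchy–Schwarz, a contradiction. ∎

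## 4 Entropy Estimates

**Asymptotic Conventions.** From now on $d$ is large, the sequence is typical, and constants are absolute. We send $n\to\infty$ first, pass to locally convergent subsequences, and suppress $o_n(1)$ errors. Inner products, norms and expectations of vectors refer to a uniform vertex or directed edge.

Let $W$ equal $-A/\sqrt{d-1}$ on mean-zero vectors and $0$ on constants. By (G1), $\|W\|\le2$. For square-integrable local functions $f,f'$ and a uniform edge $uw$,
$$|\operatorname{Cov}(f_u,f'_w)|\le2d^{-1/2}\|f\|\|f'\|.\tag{6}$$

For a star law $P$ of $(Y_o,Y_1,\dots,Y_d)$, write $h$ for differential entropy, $I=I(Y_o;Y_1)$, and
$$\mathrm{TC}=\mathbb E\,\mathrm{KL}\big(P_{Y_1,\dots,Y_d|Y_o}\,\big\|\,P_{Y_1|Y_o}^{\otimes d}\big).$$

**Lemma 4.1 (cf. [BS19]).** Let $Y=y+N$ have values in $\mathbb R$ or $\mathbb R^2$ at each vertex. Suppose $\|y\|$ is bounded and $N$ is centered Gaussian, with covariance bounded above and below uniformly in $n$. Both may depend on the graph. The limiting star law satisfies
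$$h(P)-\tfrac d2h(P^e)=h(Y_o)-\tfrac d2I-\mathrm{TC}\ge\limsup h(N)/n.$$

*Proof.* Put $J=\frac d2I+\mathrm{TC}=\mathrm{KL}(P\|P_o^{\otimes(d+1)})-\frac d2I$. For any law $\pi$ on a finite alphabet, (G4) gives $\sum_a\pi^{\otimes n}(a)e^{nJ(P_a)}\le e^{\sqrt n}$. Hence every random labelling satisfies
$$n\,\mathbb EJ(P_a)\le\mathrm{KL}(a\|\pi^{\otimes n})+\sqrt n.$$
Apply this to a quantization of $Y$, with $\pi$ the quantization of a density $p$. The empirical star law concentrates, by Gaussian concentration. Data processing and refinement of the quantization give
$$J(P)\le-\mathbb E\log p(Y_o)-\limsup h(N)/n.$$
Take $p$ to be the density of $Y_o$ mixed with a Cauchy density of vanishing weight. ∎

**Lemma 4.2.** Let all functions $f,f_i,f_i'$ of one label be centered and bounded by $M\ge2$. The following hold up to errors $O(M^Cd^{-1/4})$.

(a) If $T=\sum_{i\le2}f_i\otimes f_i'$ is symmetric, then $\frac d2I\ge\sum_i\langle f_i,Wf_i'\rangle-\|T\|_{L^2(P_o^{\otimes2})}^2$.

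(b) Suppose $s=\|f\|^2\ge1/M$. For functions $z$ and $\sigma\in[1/M,M]$ of $Y_o$,
$$\mathrm{TC}\ge\tfrac12\log s-\mathbb E\log\sigma-\mathbb E\frac{(Wf-z)^2}{2\sigma^2}.$$

*Proof.* Use the variational formula for relative entropy. For (a), test with $-2T/\sqrt d$ and expand the exponential to second order.

For (b), test with $-(Wf-z)^2/(2\sigma^2)$. By (6), $\operatorname{Var}(f(Y_1)\mid Y_o)\ge s(1-d^{-1/4})$ outside probability $O(M^Cd^{-1/4})$. On this event, Berry–Esseen bounds the exponential moment under the conditional product law by $(\sigma/\sqrt s)(1+O(M^Cd^{-1/4}))$. Elsewhere, that moment is at most one. ∎

**Lemma 4.3.** If $|r_e|\le\vartheta<1/\sqrt{d-1}$, then
$$\frac1{2n}\log\det(\Delta(r)^2+\varepsilon^2)\le-\frac1n\sum_e\log(1-r_e^2)+\varepsilon.$$
For $\vartheta=(1-\delta)/\sqrt{d-1}$, put $\Delta_\delta=\delta^2+(1-\delta)(2-W)$. It equals $1+(d-1)\vartheta^2+\vartheta A$ on mean-zero vectors, and
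$$n^{-1}\log\det\Delta_\delta=-(d/2-1)\log(1-\vartheta^2).$$

*Proof.* Local convergence lets us compute normalized traces on the universal cover. There $\Delta(r)$ is positive, and the entries of its inverse are products of $r$ along paths. Differentiating $\operatorname{tr}\log\Delta(tr)$ in $t$ shows that the normalized trace of $\log\Delta(r)$ is $-n^{-1}\sum_e\log(1-r_e^2)$. This gives the identity. The inequality follows from $\frac12\log(x^2+\varepsilon^2)\le\log x+\varepsilon/x$, since the inverse has unit diagonal. ∎

## 5 Gaussianity near the Spectral Edge

### 5.1 Input 1: A Power-Law Estimate

**Proposition 5.1.** Let $0<\varepsilon\le1/d$ and $0<\delta<1/2$. Let $v$ have mean zero and $\|v\|\le2$. Suppose
$$v=v'+v'',\quad\|v'\|_4\le2,\quad\|v''\|^2\le\tau,\qquad(2-W)v=r'+r'',$$
where $r''$ is supported on at most $pn$ vertices. Set
$$z=\delta^{3/2}+\|r'\|/\sqrt\delta+\|r''\|^2/\delta+p^{1/4}+\tau+\varepsilon.$$
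On the unit ball, the characteristic function of $(v_u,v_w)$ is within $Cz\log^C(1/\varepsilon)$ of that of the centered Gaussian with the same covariance.

*Proof.* Here $\lesssim$ hides powers of $\log(1/\varepsilon)$. We may assume $z$ is smaller than a large inverse power of this logarithm. We use the limiting star law, whose covariance differs from the empirical one by $O(\tau)$.

Take $\vartheta$ from Lemma 4.3 and $\eta^2=1-(d-1)\vartheta^2\asymp\delta$. On the star, put
$$x_i=v_i+\vartheta v_o,\qquad x_i'=v_o+\vartheta v_i,\qquad r=(\Delta_\delta v)_o,\qquad X=(r/\eta,x_1,\dots,x_d).$$
Then $x_i'=b_i\cdot X$, where $b_i=\eta e_0-\vartheta\sum_{j\ne i,\,j\ge1}e_j$ is a unit vector orthogonal to $e_i$. The pair $(x_i,x_i')$ is exchangeable.

Observe $Y_t=tX+B_t$, where $B$ is a standard Brownian motion. Let $\mathcal F$ be its filtration, and let $\mathcal G_i$ be the filtration of $(e_i\cdot Y,b_i\cdot Y)$. Write
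$$\Gamma=\operatorname{Cov}(X\mid\mathcal F),\qquad\mathsf A_i=\operatorname{Cov}((x_i,x_i')\mid\mathcal G_i)=\begin{pmatrix}a_i&c_i\\c_i&a_i'\end{pmatrix}.$$
We omit the index $i=1$ and use bars for means. Put
$$D=\mathbb E[x\mid\mathcal F]-\mathbb E[x\mid\mathcal G],\qquad S=d\,\mathbb ED^2,$$
and define $D'$ likewise using $x'$.

Comparison with the estimator $Y_t/t$ shows that $ta$, $t|c|$, $tD^2$ and $tD'^2$ have uniform exponential tails. For $t\ge\varepsilon^3$, we may treat them as $\lesssim1$, with errors smaller than any required power of $\varepsilon$.

**Step 1: The star knows little more than an edge.** Consider the noise $\eta\Delta_\delta^{-1}\xi$, with $\xi$ standard Gaussian. In the local limit, its coordinates $X$ are independent standard Gaussians. Indeed, $r/\eta=\xi_o$, and $x_i$ is the sum of $\eta(-\vartheta)^{\operatorname{dist}(i,w)}\xi_w$ over the $i$th branch. The star and edge changes of variables both have determinant $1-\vartheta^2$ in absolute value. By Lemma 4.3, pure noise attains equality in Lemma 4.1.

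Applying that lemma to $v$ plus scaled noise gives
$$I(X;\mathcal F_T)\ge\tfrac d2I((x,x');\mathcal G_T).$$
The derivative of mutual information is half the mean squared estimation error [GSV05]. Since $S=d(\bar a-\mathbb E\Gamma_{11})$, we obtain $\int_0^TS\le\int_0^T\mathbb E\Gamma_{00}$.

The right side is at most $T\|r\|^2/\eta^2\lesssim Tz$. It is also at most $2I(r;e_0\cdot Y_T)$. Revealing whether $r''=0$ bounds the latter, for $T=2$, by $C\big((\delta^4+\|r'\|^2)/\delta+p\log(1/p)\big)$. We can therefore choose $t_0\in[\varepsilon^3,2\varepsilon^3]$ and $t_1\in[1,2]$ such that
$$S(t_0)\lesssim z,\qquad S(t_1)\lesssim z^2,\qquad\int S\lesssim z^2,\qquad\int S/t\lesssim z.\tag{7}$$
All further integrals are over $[t_0,t_1]$.

**Step 2: The edge covariance is nearly deterministic.** For a function $f$ of a directed edge observation, let $\mathsf Pf$ be $\mathbb E[\frac1{d-1}\sum_{j\ne1}f_j\mid\mathcal G]$, viewed on the reversed edge. This is a Markov operator. On centered functions,
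$$\|\mathsf P^2\|_{2\to2}\le2/3.\tag{8}$$
To see this, take unit centered $f,f'$. Up to $O(1/d)$, the quantity $\langle f',\mathsf P^2f\rangle$ is the inner product of the projections onto an edge of two star averages, one at each endpoint. These averages have inner product $O(d^{-1/2})$ by (6). Their projections thus have inner product at most $1/2+O(d^{-1/2})$ in modulus.

Let $\omega=d\,\mathbb E|\Gamma e_1-ae_1-cb_1|^2$. Since $\Gamma_{12}=\Gamma_{21}$, we have $d\,\mathbb E(c_1-c_2)^2\lesssim\omega$. The function $c$ is invariant under edge reversal, so $d\|\mathsf Pc-c\|^2\lesssim\omega$. Now (8) gives $d\operatorname{Var}c\lesssim\omega$.

With $\widetilde B$ the innovation Brownian motion of $\mathcal F$, the filtering equations give
$$\mathrm dD=(\Gamma e_1-ae_1-cb_1)\cdot\mathrm d\widetilde B-(aD+cD')\,\mathrm dt.$$
Thus $S'=\omega-2d\,\mathbb E[aD^2+cDD']$. For either weight $w=1$ or $w=t$,
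$$\int w\omega\lesssim z^2+\int w\Big(S/t+\sqrt{\omega S/t}+\sqrt d\,|\bar c|\sqrt{S\,\mathbb ED'^2}\Big).\tag{9}$$

**Step 3: A nonnegative defect.** Set
$$U=x'+\eta\bar a\,(e_0\cdot B_t),\qquad V=\operatorname{Var}\big(\mathbb E[U\mid\mathcal F]\mid\mathcal G\big)\ge0.$$
Then $\mathbb ED'^2\lesssim\bar V+\eta^2t$. Decomposing $e_0$ along $b_1$ gives
$$\operatorname{Var}(U\mid\mathcal G)=(1-\eta^2t\bar a)^2a'+\eta^2(1-\eta^2)t\bar a^2.$$
Given $\mathcal F$, the variable $U$ equals $-\vartheta\sum_{j\ne1}x_j+(1-t\bar a)r$ up to a known shift. The terms involving $r$ in its conditional variance have $L^1$ norm
$$O(\|r\|_{4/3}+\|r\|\sqrt\tau+\|r\|^2)\lesssim z.$$
By the definition of $\omega$ and Step 2, the remaining term is $\vartheta^2\sum_{j\ne1}a_j$ plus a constant, with $L^2$ error $\lesssim\sqrt\omega$.

The law of total variance now gives, for $\tilde a=a-\bar a$,
$$\tilde a=(1+O(\eta^2))\mathsf P\tilde a+f_1+f_2,\qquad\|f_1\|_1\lesssim\bar V+z,\quad\|f_2\|^2\lesssim\omega,$$
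where the prefactor is deterministic. Iterate this identity $O(\log(1/\varepsilon))$ times and use (8). We get
$$\mathbb E|\tilde a|\lesssim\bar V+z+\sqrt\omega,\qquad\operatorname{Var}a\lesssim(\bar V+z)/t+\omega.\tag{10}$$
The second bound follows by pairing the iterated identity with $\tilde a$ and using $|\tilde a|\lesssim1/t$.

We compute $\bar V$ separately, from $\mathbb E\Gamma_{11}=\bar a-S/d$ and $\mathbb E\operatorname{Cov}(x,x'\mid\mathcal F)=\bar c-\mathbb EDD'$. With
$$u=\eta^2(\bar a-t\bar a^2)+\vartheta(d-2)\bar c,$$
the result is
$$|\bar V-u|\lesssim z+S/d+\sqrt{S\,\mathbb ED'^2}.\tag{11}$$
Since $\bar V$, $S/d$ and $\mathbb ED'^2$ are bounded, $|u|+\sqrt d|\bar c|\lesssim1+\sqrt S$. Equations (7) and (9) with $w=1$ give $\int\omega\lesssim z$.

**Step 4: Closing the estimates.** Let $u_*=\sup|u|$ and $\mathcal A=\int\operatorname{Var}a$. By (11), $\bar V\lesssim u_*+z+S+\sqrt{tS}$. Hence (7) and (10) give
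$$\int\bar V/t+\mathcal A\lesssim u_*+z.$$

At time $t_0$, we have $I(X;\mathcal F)\lesssim d\varepsilon^3$. Truncate $v'$ at $\varepsilon^{-1/2}$ and apply Pinsker's inequality. The posterior means of $x$ and $x'$ then have variance $\lesssim\tau+\varepsilon$. Thus $\bar V(t_0)\lesssim z$, and (11) gives $|u(t_0)|\lesssim z$.

The covariance equation $(\mathbb E\mathsf A)'=-\mathbb E\mathsf A^2$ implies
$$u'=-2\bar au-\eta^2(1-2t\bar a)(\operatorname{Var}a+\mathbb Ec^2)-2\vartheta(d-2)\operatorname{Cov}(a,c).$$
Using $\bar c^2\lesssim\eta^4+u^2$ and $\int u^2\lesssim u_*$, we obtain
$$u_*\lesssim z+\eta^2(\mathcal A+u_*)+\sqrt{z\mathcal A}.$$
Therefore $u_*$, $\mathcal A$ and $\int\bar V/t$ are all $\lesssim z$, and $\sqrt d|\bar c|\lesssim\eta^2+z$.

Now use (9) with $w=t$. Its last term is $\lesssim(\eta^2+z)z(\eta+\sqrt z)\lesssim z^2$, since $\eta^3\lesssim z$. Thus $\int t\omega\lesssim z^2$ and $\int\sqrt\omega\lesssim z$. Together with (10), this yields
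$$\int\big(\mathbb E|\mathsf A-\mathbb E\mathsf A|+\mathbb E|\mathsf A-\mathbb E\mathsf A|^2\big)\lesssim z.$$

**Step 5: Gaussian approximation.** The $\mathcal G_t$-conditional expectation of the edge observation at time $t_1$ is a martingale with diffusion matrix $I+(t_1-t)\mathsf A$. Its variance at $t_0$ is $\lesssim z$. Its instantaneous covariance differs from its mean by $\lesssim z$ in integrated $L^1$ norm. Itô's formula shows that its terminal characteristic function is within $\lesssim z$ of the matching Gaussian at bounded frequencies. Dividing by the characteristic function of the observation noise finishes the proof. ∎

### 5.2 Input 2: A Sharp Bound for Bounded Vectors

Write $\mathrm{He}_3(x)=x^3-3x$.

**Lemma 5.2.** Let $\lambda=d^{-c}$ with $c>0$ sufficiently small and $d$ large. Suppose $\|m\|_\infty\le1/\lambda$, $\|(2-W)m\|\le\lambda^{200}$, and the first six moments of $m$ are within $\lambda^{200}$ of the standard Gaussian moments. If $\|v\|_\infty\le\lambda^{-4}$, then
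$$\langle\mathrm{He}_3(m),v\rangle^2\le6\langle v,(2-W)v\rangle+O(\lambda).$$

*Proof.* We may assume $v$ is orthogonal to $1$ and $m$, at negligible cost. Take $\alpha=\lambda^{10}$, $\delta=\lambda^{30}$ and $\eta=\lambda^{100}$. Apply Lemma 4.1 to the labels
$$Y^1=m+\eta\Delta_\delta^{-1}\xi,\qquad Y^2=\alpha v+\Delta_\delta^{-1/2}\xi',$$
with independent standard Gaussian vectors $\xi,\xi'$. All estimates below have error $O(\alpha^2\lambda)$.

By Lemma 4.3, the noise entropy per vertex is $\log(2\pi e\eta)-3/4$. The second noise $N$ satisfies $\|N\|^2=1$ and $\langle N,(2-W)N\rangle=1$. Regressing $Y^2$ on $\mathrm{He}_3(Y^1)$ and using Gaussian entropy maximization,
$$h(Y_o)\le\log(2\pi e)+\tfrac{\alpha^2}2\big(\|v\|^2-\tfrac16\langle\mathrm{He}_3(m),v\rangle^2\big).$$
Clipping the labels at $\lambda^{-2}$ has negligible effect on their moments. Lemma 4.2(a), with $T=Y^1\otimes Y^1+\frac12Y^2\otimes Y^2$, gives
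$$\tfrac d2I\ge\tfrac54+\tfrac{\alpha^2}2\big(\|v\|^2-\langle v,(2-W)v\rangle\big).$$
Lemma 4.2(b), with $f=Y^1$, $z=2Y^1$ and $\sigma=\eta$, gives $\mathrm{TC}\ge-\log\eta-\frac12$. On substitution into Lemma 4.1, the constant terms cancel. Divide by $\alpha^2$. ∎

### 5.3 The Fourth Cumulant Inequality

Let $F$ be a symmetric homogeneous quartic satisfying
$$F(x,y)=\tfrac16(x^4+y^4)-x^2y^2+O(d^{-1/2})(x^4+y^4).\tag{12}$$
Assume it has mean zero under centered Gaussian pairs with equal variances and correlation $-2\sqrt{d-1}/d$.

**Proposition 5.3.** Fix $c_0>0$. If $\|m\|=1$, $\|m\|_4\le2$, and $\langle m,(2-W)m\rangle\le L$ with $0<L\le d^{-c_0}$, then
$$\mathbb EF(m_u,m_w)\ge-\big(\sqrt{32/3}+o_d(1)\big)\sqrt L,\qquad\mathbb Em^6\ge15-o_d(1).$$
The errors are uniform in $L$.

*Proof.* **Truncation.** Choose even cutoffs $\chi,\chi'$ with values in $[0,1]$ and Fourier decay $O(e^{-c\sqrt{|\xi|}})$. Let $\chi$ equal one on $|x|\le1$ and vanish for $|x|\ge2$. Let $\chi'$ equal one on $1/10\le|x|\le2$ and vanish outside $1/20\le|x|\le3$. Define
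$$F_K(x,y)=F(x,y)\chi(x/K)\chi(y/K)-K^4\big(\chi'(x/K)+\chi'(y/K)\big),$$
and $\Phi_K(v)=\mathbb EF_K(v_u,v_w)$. The gradient of $\Phi_K$ is $O(K^2)$-Lipschitz.

Put $f(x)=x^2\mathbf1_{|x|>K/10}$. Where $\max(|x|,|y|)\ge K$, we have $F\ge(x^4+y^4)/7-f(x)f(y)$. By (6), $\mathbb Ef(m_u)f(m_w)=O(K^{-2}+d^{-1/2})\mathbb Ef^2$. This error is absorbed by the quartic tail and the $\chi'$ terms. Hence $\mathbb EF(m_u,m_w)\ge\Phi_K(m)$ for large $K$ and $d$.

For $v$ as in Proposition 5.1, Fourier inversion gives
$$|\Phi_K(v)|\le K^C\big(z\log^C(1/\varepsilon)+\langle v,(2-W)v\rangle+e^{-c\sqrt K}\big).\tag{13}$$
Likewise, $\Pr(K\le|v|\le2K)\le Cz\log^C(1/\varepsilon)+Ce^{-c\sqrt K}$. In every application below we take $v'=m$.

**The Lowest Frequencies.** Let $P$ with a subscript denote a spectral projection of $2-W$. Set
$$K=\log^3(1/L),\qquad\lambda_0=L^{5/11},\qquad m_0=P_{\le\lambda_0}m.$$
Then $\|m-m_0\|^2\le L^{6/11}$ and $\|(2-W)m_0\|\le L^{8/11}$. Proposition 5.1 applies to $m_0$ with $\delta=L^{4/11}$, $\varepsilon=L/d$ and $z=O(L^{6/11})$. In particular, $m$ converges weakly to a standard Gaussian as $d\to\infty$, which proves the sixth moment bound. With $g=\nabla\Phi_K(m_0)$, we also get
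$$\Phi_K(m)=\langle g,m-m_0\rangle+o_d(\sqrt L).\tag{14}$$

Let $\lambda_1=d^{-c_1}$, with $c_1$ sufficiently small depending on $c_0$. For $\lambda\in[\lambda_0,\lambda_1]$, put $K_\lambda=\log^3(1/\lambda)$ and $g_\lambda=\nabla\Phi_{K_\lambda}(m_0)$. Summing the tail bound for $m_0$ over dyadic levels between $K_\lambda/20$ and $3K$ gives
$$\|g-g_\lambda\|\le L^{3/11}\log^C(1/L)+\lambda^{100}\le\lambda^{0.59}.\tag{15}$$
At scale $\lambda$ we use $\varepsilon=\lambda^{10}/d$, so the losses in (13) are powers of $\log(1/\lambda)$.

**Intermediate Frequencies.** Let $y$ be a unit vector in the range of $P_{\le\lambda}$. Apply (13) at level $K_\lambda$ to $m_0$ and $m_0+\lambda^{3/5}y$, with $\delta=\lambda^{4/5}$. In both cases $z=O(\lambda^{6/5})$. Taylor expansion and (15) give $\|P_{\le\lambda}g\|=O(\lambda^{0.59})$. Summing over dyadic spectral intervals,
$$|\langle g,P_{(\lambda_0,\lambda_1]}m\rangle|\le C\sum_{\lambda\text{ dyadic}}\lambda^{0.59}\sqrt{L/\lambda}=o_d(\sqrt L).\tag{16}$$

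**High Frequencies.** Put $y=P_{>\lambda_1}m/\sqrt L$, $\lambda=\lambda_1^2$, and
$$\|h\|_*^2=\langle h,(2+\lambda-W)h\rangle.$$
Then $\|y\|_*^2\le1+\lambda_1$. Let $v$ be the $\|\cdot\|_*$-projection of $y$ onto the cube $\|v\|_\infty\le\lambda^{-4}$. Both $v$ and $h=y-v$ have $*$-norm at most $\|y\|_*$, and hence ordinary norm $O(\lambda^{-1/2})$. By (15), we may replace $g$ by $g_\lambda$ when pairing with them.

The vector $(2+\lambda-W)h$ has bounded norm. It is supported where $|v|=\lambda^{-4}$, a set of density $O(\lambda^7)$. In particular, $h$ has mean $O(\lambda^{7/2})$, which we subtract. Apply (13) to $m_0+\alpha h$ with $\alpha=\lambda^{1.1}$ and $\delta=\lambda^{0.8}$. We may take
$$\|r'\|=O(\alpha\sqrt\lambda),\qquad\|r''\|=O(\alpha),\qquad p=O(\lambda^7),\qquad\tau=O(\alpha^2/\lambda).$$
Thus $z=O(\alpha\lambda^{0.1})$, and Taylor expansion gives $\langle g_\lambda,h\rangle=o_d(1)$.

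Finally, let $\hat m$ be $m_0$ clipped at $K_\lambda$. The Gaussian approximation and dyadic tail bound apply up to any fixed power of $1/\lambda$. Beyond that, use $\|m\|_4\le2$ and $\|m-m_0\|\le L^{3/11}$. For small $c_1$, these show that $\hat m$ satisfies the hypotheses of Lemma 5.2. By (12) and (6),
$$\|g_\lambda-\tfrac43\mathrm{He}_3(\hat m)\|\le\lambda.$$
Lemma 5.2 gives $|\langle g_\lambda,v\rangle|\le\frac43\sqrt6+o_d(1)$. Combine this with (14) and (16). ∎

## 6 Absence of Nontrivial Fixed Points

We now prove Theorem 1.3.

### 6.1 Equations for the Magnetizations

Suppose rigidity fails along a subsequence. Replacing $x$ by $\mathsf{BP}(x)$, we may assume the messages are bounded. Put
$$H_v=\sum_{w\sim v}\psi(x_{w\to v}),\qquad m=\tanh H.$$
The map $(x,x')\mapsto(x+\psi(x'),x'+\psi(x))$ is bi-Lipschitz. It sends $(x_{v\to w},x_{w\to v})$ to $(H_v,H_w)$, up to vanishing mean square error. Hence $q=\lim\|m\|^2>0$.

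To invert this map, write $t=-\theta$ and
$$a=\frac{m_v-tm_w}{1-t^2},\qquad b=\frac{m_w-tm_v}{1-t^2}.$$
Then $\tanh x_{w\to v}=\zeta b$, where $\zeta\in[1-\theta,1+\theta]$ solves $\zeta=1+t\zeta^2ab$. Therefore
$$H_v=\sum_{w\sim v}\Big(tb+t^2ab^2+\tfrac13t^3b^3+O\big(\theta^3(|m_v|+|m_w|)^5\big)\Big).\tag{17}$$

### 6.2 Large Magnetization

Suppose $q\ge\kappa=d^{-c_0}$, where $c_0$ is a sufficiently small absolute constant. Pairing (17) with $m$ gives $q\le2\rho q+O(d^{-1/2})$, so $\rho\ge1/3$. Put
$$\phi(y)=\rho\tanh y,\qquad k=\mathbb E\phi'(H)=\rho(1-q).$$
By (17) and (6),
$$\|H-c+k\phi(H)-W\phi(H)\|=O(d^{-1/2}),\qquad c=-\theta d\,\mathbb Em.\tag{18}$$
Thus $\|H-c\|\le4$. Since $c$ and $\mathbb Em$ have opposite signs, $|c|\le20$. It follows that $\mathbb Em=O(d^{-1/2})$ and that $k$ is bounded below.

**The Perturbation.** Set $\varepsilon=\kappa^4$, $K=\kappa^{-8}$, $M=\kappa^{-5}$ and $\eta=\kappa^{50}$. Define
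$$D=\operatorname{diag}\phi'(H),\qquad\widehat\Delta=I+kD-D^{1/2}WD^{1/2},\qquad S(y)=\min(\cosh y,K).$$
Let $Y=H+\eta S(H)N$, where $N$ is centered Gaussian with covariance $(\widehat\Delta^2+\varepsilon^2)^{-1}$. The entropy estimates below have error $O(\kappa^4)$.

For $r_{uv}=-\theta\operatorname{sech}H_u\operatorname{sech}H_v$, inequality (6) shows that $\widehat\Delta$ and $\Delta(r)$ differ by $O(d^{-1/2})$ in normalized Hilbert–Schmidt norm. It also gives $n^{-1}\sum_er_e^2=k^2/2+O(d^{-1/2})$. Lemma 4.3 and the Hoffman–Wielandt inequality bound the noise entropy per vertex below by
$$\tfrac12\log(2\pi e)+\mathbb E\log(\eta S)-k^2/2.\tag{19}$$

The derivative of the residual in (18), with $c$ and $k$ held fixed, is $J=I+kD-WD$. It satisfies $\|S^{-1}JS-\widehat\Delta\|=O(1/K)$. Since $\mathbb E\|\widehat\Delta N\|^2\le1$, Taylor expansion gives
$$\left\|\frac{Y-c+k\phi(Y)-W\phi(Y)}{\eta S(Y)}\right\|\le1+O(\kappa^4).$$
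With $s=\operatorname{Var}\phi(Y)\asymp q$, Lemma 4.2(b) gives
$$\mathrm{TC}\ge\tfrac12\log s-\mathbb E\log(\eta S)-\tfrac12.\tag{20}$$

**The Remaining Entropies.** Let $\hat Y$ be $Y$ clipped at $M$. This changes $\phi$ by $O(e^{-M})$. Define $u$ and $\tau\ge0$ by
$$\operatorname{Cov}(\hat Y,\phi)=su,\qquad\operatorname{Var}\hat Y=s(u^2+\tau).$$
Both $\phi(y)$ and $y-\phi(y)$ are increasing, so $u\ge1$.

Center $\phi$, and let $\chi$ be the centered version of $\big(\hat Y+\frac{k-u}2\phi\big)/s$. Apply Lemma 4.2(a) with $T=\frac12(\chi\otimes\phi+\phi\otimes\chi)$. The clipping term $\mathbb E[\chi(Y-\hat Y)]$ is nonnegative, so
$$\tfrac d2I\ge\tau/2+(u+k)^2/4.\tag{21}$$

For $0\le a\le1-k$, use a Gaussian reference density in the coordinate $y-a\phi(y)$ on $|y|\le M$. Mix it with a Cauchy density of weight $1/M$ to cover the tail, which has probability $O(M^{-2})$. Convexity gives $-\mathbb E\log(1-a\phi')\le-k\log(1-a)$, and hence
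$$h(Y_o)\le\tfrac12\log\big(2\pi es((u-a)^2+\tau)\big)-k\log(1-a).\tag{22}$$

Substituting (19)–(22) into Lemma 4.1 yields $\Sigma(a)\ge-O(\kappa^4)$, where
$$\Sigma(a)=\tfrac12+\tfrac12\log\big((u-a)^2+\tau\big)-k\log(1-a)-\frac\tau2-\frac{(u+k)^2}4+\frac{k^2}2.$$

**The Contradiction.** Let $j=1-k\ge q$. If $u\le2-k$, take $a=(u-k)/2\in[j/2,j]$. Using $1+\log x\le x$ and $k\le1-a$,
$$\Sigma(a)\le-\frac{a^2}2+k\big(-a-\log(1-a)\big)\le-\frac{ja^2}2+\frac{a^3}3\le-\frac{j^3}{24}.$$
If $u>2-k$, take $a=j$. In this region $\Sigma(j)$ decreases in both $\tau$ and $u$, so the bound at $u=2-k$ applies. In either case $\Sigma(a)\le-\kappa^3/24$, a contradiction for large $d$.

### 6.3 Small Magnetization

Now suppose $0<q<d^{-c_0}$. Let $F^\theta$ be the symmetrization of
$$m_v^4/3-d\,m_v\big(t^2ab^2+t^3b^3/3\big).$$
Pair (17) with $m$ and use $x\operatorname{artanh}x\ge x^2+x^4/3+x^6/5$. With $\tilde m=m/\sqrt q$ and $L_0=\langle\tilde m,(2-W)\tilde m\rangle\ge0$, this gives
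$$0\ge(1-\rho)^2+\rho L_0+q\,\mathbb EF^\theta(\tilde m_u,\tilde m_w)+\big(\tfrac15-O(d^{-1/2})\big)q^2\,\mathbb E\tilde m^6.\tag{23}$$

The definition of $F^\theta$ gives
$$F^\theta=\tfrac16(x^4+y^4)-\rho^2\big[x^2y^2+O(d^{-1/2})(x^4+y^4)\big],$$
$$\theta\,\partial_\theta F^\theta=-2\rho^2\big[x^2y^2+O(d^{-1/2})(x^4+y^4)\big].$$
By (6), $\mathbb E\tilde m_u^2\tilde m_w^2=1+O(d^{-1/2})\mathbb E\tilde m^4$. Thus (23) implies
$$\mathbb E\tilde m^4\le3+o_d(1),\qquad\rho=1-o_d(1),\qquad L_0=O(q).$$
The derivative formula then shows that $\mathbb EF^\theta\ge\mathbb EF^{\theta_*}$, where $\theta_*=1/\sqrt{d-1}$.

The quartic $F^{\theta_*}$ satisfies (12). For a Gaussian pair with equal variances and correlation $-2\sqrt{d-1}/d$, the variables $a,b$ are independent with a common variance $\sigma^2$. Since $m_v=a+tb$, the mean of $F^{\theta_*}$ is
$$\sigma^4(1+\theta_*^2)\big(1-(d-1)\theta_*^2\big)=0.$$
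Proposition 5.3 therefore applies with $L=L_0+q^3\le d^{-c_0/2}$. Substituting it into (23),
$$0\ge(1-o_d(1))L-\big(\sqrt{32/3}+o_d(1)\big)q\sqrt L+(3-o_d(1))q^2\ge\big(\tfrac13-o_d(1)\big)q^2.$$
This is impossible for large $d$. All estimates in Sections 6.2 and 6.3 are uniform in $\rho<1$ and $q>0$, so a single $d_0$ works. This proves Theorem 1.3. ∎
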